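\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[subsection]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[theor]{Remarks}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\J}{\mathcal J}
\newcommand{\hh}{\hat h}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Nm}{\mathbf N}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Preperiodic points in the field of singular moduli.}
\author{Claude}
\date{Autonomous unpublished manuscript}

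\begin{abstract}
We prove that a rational map of degree at least two over a number field has finitely many preperiodic points in the field generated by all singular moduli. For maps other than power, Chebyshev and Latt\`es maps, we prove the same finiteness and the dynamical Lehmer conjecture in $K^{\ab}$, where $K$ is any abelian extension of finite exponent of a number field. For such maps we also bound the degree of a preperiodic point that is abelian over a number field $F$ in terms of the degree of $F$ alone. This last bound is polynomial under the Generalized Riemann Hypothesis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

\subsection{Preperiodic points in infinite extensions.}

Let $k$ be a number field and let $f\in k(z)$ have degree $d\geq2$. A point $\alpha\in\PP^1(\ol k)$ is \emph{preperiodic} if its forward orbit is finite, or equivalently if its canonical height $\hh(\alpha)$ is zero. By Northcott's theorem a number field contains finitely many such points. We are concerned with the infinite extensions of $k$ in which this remains true.

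The roots of unity are preperiodic for $z^d$, and they all lie in $\QQ^{\ab}$. Elliptic curves with complex multiplication give similar examples. One therefore sets the following maps apart.

\begin{defi}
The map $f$ is \emph{special} if it is conjugate over $\ol k$ to $z^{\pm d}$, to plus or minus a Chebyshev polynomial, or to a Latt\`es map.
\end{defi}

Dvornicich and Zannier \cite{DZ} proved that a non-special polynomial has finitely many preperiodic points in the field generated over $k$ by the roots of unity, which are the special points of $\mathbf G_m$. The special points of the modular curve are the \emph{singular moduli}, the $j$-invariants of the elliptic curves with complex multiplication. Let $\J$ be the field generated over $\QQ$ by all of them. The modular form of the problem asks whether $f$ has finitely many preperiodic points in $k\J$.

The local degrees of $\J$ are infinite at every prime. Moreover $\J$ involves the ring class fields of all imaginary quadratic fields at once, so it is not contained in an abelian extension of any number field. The two usual sources of lower bounds for heights are thus unavailable.

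\subsection{The results.}

\begin{theor}\label{thmJ}
Every $f\in k(z)$ of degree at least two has finitely many preperiodic points in $\PP^1(k\J)$.
\end{theor}

For non-special maps we obtain more, in much larger fields.

\begin{theor}\label{thmK}
Suppose that $f$ is not special. Let $K$ be an abelian extension of $k$ of finite exponent, possibly of infinite degree, and let $K^{\ab}$ be the maximal abelian extension of $K$.
\begin{enumerate}
\item The map $f$ has finitely many preperiodic points in $\PP^1(K^{\ab})$.
\item There is $c>0$ such that every other $\alpha\in\PP^1(K^{\ab})$, of degree $N$ over $k$, satisfies
$$\hh(\alpha)\geq c\,\frac{\log(2N)\,\log\log(3N)}{N}.$$
\end{enumerate}
\end{theor}

Part (2) contains, for the points of $K^{\ab}$, the inequality $\hh(\alpha)\geq c/N$ predicted by the dynamical Lehmer conjecture \cite[Conjecture 3.25]{Si}. The logarithmic gain has the following consequence.

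\begin{cor}\label{corback}
With $f$ and $K$ as in theorem~\ref{thmK}, the backward orbit $\bigcup_{j\geq0}f^{-j}(a)$ of any $a\in\PP^1(\ol k)$ has finitely many points in $\PP^1(K^{\ab})$.
\end{cor}

The proof also gives a bound that is uniform in the base field.

\begin{theor}\label{thmF}
Suppose that $f$ is not special. There is a constant $C=C(k,f)$ with the following property. Let $F$ be an extension of $k$ of degree $m$, and let $\alpha\in\PP^1(F^{\ab})$ be preperiodic.
\begin{enumerate}
\item One has $[k(\alpha):k]\leq(2m)^{Cm}$.
\item Under the Generalized Riemann Hypothesis (GRH) for Dedekind zeta functions, one has $[k(\alpha):k]\leq(2m)^{C}$.
\end{enumerate}
\end{theor}

\begin{rems}
(a) The GRH is used only in theorem~\ref{thmF}(2).

(b) Let $K$ be the compositum of all quadratic extensions of $k$. Then $K^{\ab}$ contains the fields of definition of all special points on all modular curves. The same holds for the Hilbert modular varieties attached to a totally real field whose Galois closure lies in $k$.

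(c) We do not obtain a lower bound for $\hh$ independent of $N$. Nor do we treat the field generated by all special points of $\mathcal A_g$ for $g\geq2$, since section~\ref{proofK} uses that $K/k$ is abelian.
\end{rems}

\subsection{Some remarks on earlier work.}

The proof in \cite{DZ} rests on Loxton's theorem on sums of roots of unity. It was extended to certain rational maps by Ostafe \cite{Os} and Chen \cite{Ch}. Abelian points in backward orbits are the subject of a conjecture of Andrews and Petsche \cite{AP} and of work of Ferraguti, Ostafe and Zannier \cite{FOZ}. These papers concern abelian extensions of one fixed number field. That case is included in theorem~\ref{thmK}, but our contribution lies in allowing the base field to be infinite or to vary.

For the Weil height, Frobenius congruences give lower bounds in abelian extensions, by Amoroso--Dvornicich \cite{AD} and Amoroso--Zannier \cite{AZ}. Amoroso, David and Zannier \cite{ADZ} asked whether there is such a bound in $K^{\ab}$ when $K$ is an infinite Galois extension of bounded local degree. Galateau \cite{Ga} treated subfields of $\J$ generated by singular moduli with supersingular reduction above a fixed prime. We know of no earlier finiteness theorem for the preperiodic points of arbitrary rational maps in the whole of $\J$.

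Several of our tools come from elsewhere. Proposition~\ref{pairs} is a form of an inequality of Baker \cite{Ba}, and the bases used to prove it are of the kind introduced by Baker and by Looper \cite{Lo}. Discriminants of points of small height in abelian extensions of finite exponent were exploited by Bombieri and Zannier \cite{BZ}. Arithmetic jets, and the link between invariant forms modulo $p$ and special maps, are due to Buium \cite{Bu1,Bu2}. Dividing the differential of a lift of Frobenius by $p$ is a classical device \cite{DI}. Setting B\'ezout's theorem against a large Galois orbit, at a small auxiliary prime, is the technique applied to Hecke correspondences in \cite{EY,KY}.

\subsection{Conventions.}

We write $\Gamma_F=\Gal(\ol k/F)$, and $\Nm\p$ for the norm of a prime $\p$. For $\alpha\in\PP^1(\ol k)$ of degree $N$ over $k$ we put
$$H=H(\alpha)=N\hh(\alpha)+\log(2N).$$
The letter $C$ denotes a positive constant depending only on $k$ and $f$, and in section~\ref{proofK} also on the exponent of $K/k$. Its value may change from one occurrence to the next.

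\subsection{Organization of the paper.}

Section~\ref{reduction} deduces theorem~\ref{thmJ} and corollary~\ref{corback} from theorem~\ref{thmK}, and states the main inequality, theorem~\ref{main}. Section~\ref{prelim} collects preliminaries. The main inequality is proved in sections~\ref{criterion}, \ref{curves} and~\ref{conditions}. Theorems~\ref{thmK} and~\ref{thmF} are derived from it in section~\ref{choice}.

\section{Reduction and strategy.}\label{reduction}

\subsection{First reduction.}

\begin{prop}
Theorem~\ref{thmK} implies corollary~\ref{corback} and theorem~\ref{thmJ}.
\end{prop}

\begin{proof}
If $f^j(\alpha)=a$ then $N\leq[k(a):k]d^j$ and $\hh(\alpha)=d^{-j}\hh(a)$. So $N\hh(\alpha)$ is bounded on the backward orbit. By theorem~\ref{thmK} its points in $K^{\ab}$ have bounded degree, and Northcott's theorem gives the corollary.

A singular modulus lies in a ring class field of an imaginary quadratic field. Hence $k\J\subset K^{\ab}$, where $K$ is the compositum of the quadratic extensions of $k$. This proves theorem~\ref{thmJ} for non-special $f$.

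Let $f$ be special. There are a group $G$, equal to $\mathbf G_m$ or to an elliptic curve, a non-constant map $\pi:G\to\PP^1$ and an endomorphism $a$ of $G$ of degree $d$ with $f\circ\pi=\pi\circ a$. (See \cite{Mi}; we put the origin at a fixed point of the affine map lifting $f$.) Enlarge $k$ so that these are defined over $k$ and $k/\QQ$ is Galois, of degree $n$. With at most two exceptions, the preperiodic points of $f$ are the $\pi(P)$ with $P$ torsion.

Put $B=\mathbf G_{m,\QQ}$ in the first case and $B=\operatorname{Res}_{k/\QQ}G$ in the second. There is an integer $c\geq1$ such that, for every $u\in\hat\ZZ^*$, some $\sigma\in\Gamma_\QQ$ acts on $B_{\rm tors}$ as the scalar $u^c$. For abelian varieties this is a theorem of Serre \cite[Th\'eor\`eme 3]{Wi}.

The element $\tau=\sigma^{2n}$ fixes $k$ and all quadratic fields. Let $\iota$ be a complex conjugation. Ring class fields are generalized dihedral over $\QQ$ \cite[Lemma 9.3]{Cox}, so $\iota\tau\iota^{-1}=\tau^{-1}$ on $\J$. Thus $\tau\iota\tau\iota^{-1}$ fixes $k\J$, and it acts on $G_{\rm tors}$ as $u^{4nc}$.

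If $\pi(P)\in\PP^1(k\J)$, all the points $u^{4nc}P$ therefore lie in one fibre of $\pi$. This bounds the order of $P$.
\end{proof}

\subsection{Second reduction.}

The remaining theorems will be deduced from one inequality.

\begin{theor}\label{main}
Suppose that $f$ is not special. There are constants $p_0$ and $C$, depending only on $k$ and $f$, such that the following holds.

Let $\alpha\in\PP^1(\ol k)$ have degree $N$ over $k$. Let $F$ be an extension of $k$ of degree $m$ such that $F(\alpha)/F$ is abelian. Let $v$ be a prime of $F$ of norm $q$, lying above the prime $\p$ of $k$ and the rational prime $p$. Assume that:
\begin{enumerate}
\item $p>p_0$ and $k_\p=\QQ_p$;
\item $\p$ is unramified in $k(\alpha)$.
\end{enumerate}
Then $N\leq(mq)^CH(\alpha)$.
\end{theor}

\subsection{Strategy.}

Let $\phi$ be the Frobenius automorphism of $\QQ_p^{\nr}$. To an integer $z$ of this field we attach its \emph{jet}, the reduction modulo $p$ of the pair $(z,(\phi(z)-z^p)/p)$. The map $f$ acts on the plane of jets.

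The first step (section~\ref{criterion}) is geometric. We show that $f$ is special if some curve of degree at most $T$ in this plane, not a vertical line, keeps degree at most $T$ under $C\log T$ iterations. The number of iterations must be logarithmic for the final bound to be polynomial.

The second step (section~\ref{curves}) uses the product formula. Since the Frobenius element at $v$ is central in $\Gal(F(\alpha)/F)$, the jets of the $F$-conjugates of a point $\alpha$ of small height lie on a curve of degree $T=(mq)^C$. The same holds for the first iterates of $\alpha$.

If $\alpha$ has many conjugates, B\'ezout's theorem forces a component of the first curve to be mapped into all the others (section~\ref{conditions}). This contradicts the first step and proves theorem~\ref{main}.

Finally (section~\ref{choice}), few primes ramify in the field generated by a point of very small height. This provides a small prime $p$. For a preperiodic point of $K^{\ab}$ it also allows us to take $m=N^{o(1)}$.

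\section{Preliminaries.}\label{prelim}

\subsection{Heights and bases of forms.}

We refer to \cite{Si} for canonical heights. Lift $f$ to a pair $\Phi=(P,Q)$ of coprime binary forms of degree $d$ with coefficients in $\mathcal O_k$. A prime of $k$ is \emph{good} if it does not divide their resultant. Let $S$ be the finite set of the other places, including the archimedean ones.

For a place $w$ of a number field $E\supset k$, let $|\cdot|_w$ extend the usual absolute value on $\QQ_w$, and put $n_w=[E_w:\QQ_w]/[E:\QQ]$. For $z\in E^2\setminus\{0\}$ set
$$G_w(z)=\lim_{j\to\infty}d^{-j}\log\|\Phi^j(z)\|_w,$$
with the maximum norm. Then $G_w\circ\Phi=dG_w$. The difference $G_w-\log\|\cdot\|_w$ is bounded by $C$ in absolute value, and vanishes above the good primes. If $\wt x$ is a lift of $x\in\PP^1(E)$, then $\hh(x)=\sum_wn_wG_w(\wt x)$.

\begin{lem}\label{basis}
For $n\geq1$, the $k$-vector space of binary forms of degree $n$ has a basis $b_0,\dots,b_n$ with coefficients in $\mathcal O_k$ such that, for $w$ above $S$,
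$$\log|b_i(z)|_w\leq nG_w(z)+C\log(2n).$$
\end{lem}

\begin{proof}
The ideal $(P,Q)$ contains all forms of degree at least $2d-1$. So the monomials of degree at most $2d-2$ generate $k[X_0,X_1]$ as a $k[P,Q]$-module. By induction, the forms of degree $n$ are spanned by the products
$$\prod_{0\leq j\leq\log_dn}\mu_j\circ\Phi^j,$$
where the $\mu_j$ are such monomials and $\sum_jd^j\deg\mu_j=n$. As
$$\log|\mu_j(\Phi^jz)|_w\leq(\deg\mu_j)(d^jG_w(z)+C),$$
any basis extracted from these products will do.
\end{proof}

\subsection{Congruences between conjugates.}

For each good prime $\p$, extend the normalized valuation $\ord_\p$ to $\ol k$. For distinct $x,y\in\PP^1(\ol k)$ put $\langle x,y\rangle_\p=\ord_\p\det(\wt x,\wt y)\geq0$, where the lifts have norm one.

\begin{prop}\label{pairs}
Let $\alpha_1,\dots,\alpha_N$ be the conjugates of $\alpha$ over $k$. Then
$$\sum_{\p\ \mathrm{good}}\log\Nm\p\sum_{i<j}\langle\alpha_i,\alpha_j\rangle_\p\leq CNH.$$
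\end{prop}

\begin{proof}
We may assume $N\geq2$. Take the basis of lemma~\ref{basis} in degree $N-1$, and put $\Delta=\det(b_i(\wt\alpha_j))$. By Vandermonde's formula, $\Delta=c\prod_{i<j}\det(\wt\alpha_i,\wt\alpha_j)$ with $c\in\mathcal O_k\setminus\{0\}$. The numbers
$$\lambda_w=\log|\Delta|_w-(N-1)\sum_jG_w(\wt\alpha_j)$$
do not depend on the lifts, and the product formula gives
$$\sum_wn_w\lambda_w=-N(N-1)\hh(\alpha).$$
Above $S$, expanding the determinant gives $\lambda_w\leq CN\log(2N)$. The places above a good prime $\p$ contribute at most
$$-\frac{\log\Nm\p}{[k:\QQ]}\sum_{i<j}\langle\alpha_i,\alpha_j\rangle_\p$$
to the sum. The proposition follows.
\end{proof}

\begin{cor}\label{inertia}
Let $s_\p$ be the number of conjugates of $\alpha$ that are not fixed by an inertia group at $\p$. Then $\sum_{\p\ \mathrm{good}}s_\p\log\Nm\p\leq CNH$.
\end{cor}

\begin{proof}
Consider an orbit of inertia of size $r\geq2$, and a point $x$ in it. After replacing $x$ by $1/x$ if necessary, $x$ is integral. It has degree $r$ over $k_\p^{\nr}$, so $\ord_\p(x-a)\geq1/r$ for some $a\in k_\p^{\nr}$. The same holds, with the same $a$, throughout the orbit. The pairs in the orbit thus contribute at least $(r-1)/2\geq r/4$ to $\sum_{i<j}\langle\alpha_i,\alpha_j\rangle_\p$.
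\end{proof}

\subsection{A numerical test for special maps.}

\begin{defi}
Let $\psi$ be a separable rational map over an algebraically closed field, with local degrees $e_\psi(x)$. Put
$$\varepsilon_\psi(y)=\max_{\psi(x)=y}e_\psi(x),\qquad b(\psi)=\sum_{y\in\PP^1}\Big(1-\frac1{\varepsilon_\psi(y)}\Big).$$
\end{defi}

We use the following characterization \cite[Theorem 4.1]{Mi}. The map $f$ is special if there is a function $\nu$ from the complement of the exceptional set of $f$ to the positive integers, equal to $1$ outside the postcritical set, such that $\nu(f(x))=e_f(x)\nu(x)$ for all $x$.

\begin{lem}\label{test}
If $f$ is not special, there are $M\geq1$ and $p_0\geq d$ such that every prime of $k$ of residue characteristic greater than $p_0$ is good, and the reduction $\ol f$ at this prime satisfies $b(\ol f^M)>2$.
\end{lem}

\begin{proof}
Local degrees do not decrease under good reduction, and distinct critical values of $f^M$ stay distinct at almost all primes. So it suffices to find $M$ with $b(f^M)>2$ in characteristic zero. Suppose that $b(f^M)\leq2$ for all $M$. For $\psi=f^M$ the Riemann--Hurwitz formula gives
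\begin{equation}\label{defect}
\sum_x\Big(1-\frac{e_\psi(x)}{\varepsilon_\psi(\psi(x))}\Big)=2+d^M(b(\psi)-2)\leq2.
\end{equation}
All the terms on the left are non-negative.

The numbers $\varepsilon_{f^M}(y)$ are non-decreasing in $M$. Let $\nu(y)\leq\infty$ be their limit. It equals $1$ outside the postcritical set, it exceeds $1$ at no more than four points, and $\nu(f(x))\geq e_f(x)\nu(x)$.

Suppose that the last inequality is strict at some $x$, and put $a=e_f(x)\nu(x)<\infty$. For large $M$ we have $\varepsilon_{f^{M+1}}(f(x))\geq a+1$. Each point of $f^{-M}(x)$ then contributes at least $1/(a+1)$ to the sum (\ref{defect}) for $f^{M+1}$. There are at least $d^M/\nu(x)$ such points, which is impossible for large $M$.

Thus $\nu(f(x))=e_f(x)\nu(x)$ everywhere. The set where $\nu=\infty$ is finite and totally invariant, so it lies in the exceptional set. Hence $f$ is special.
\end{proof}

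\section{The geometric criterion.}\label{criterion}

In this section $p$ is a prime, $W$ is the ring of integers of $\QQ_p^{\nr}$, $\kappa=\ol{\mathbb F}_p$ is its residue field and $\phi$ is its Frobenius automorphism.

\subsection{Jets.}\label{jets}

For $z\in W$ put $\delta z=(\phi(z)-z^p)/p$ and $J(z)=(\ol z,\ol{\delta z})\in\kappa^2$. The map $J$ is surjective, because $\delta(z+pu)\equiv\delta z+u^p\pmod p$. We write $(x,w)$ for the coordinates of $\kappa^2$.

Let $\psi=A/B\in\QQ_p(x)$ have degree $n\geq1$ and good reduction, with $A,B\in\ZZ_p[x]$ coprime modulo $p$. Let $\Lambda_\psi\in\mathbb F_p(x)$ be the reduction of $(\psi(x^p)-\psi(x)^p)/p$, and put
$$\psi_*(x,w)=\big(\ol\psi(x),\ \ol\psi'(x)^pw+\Lambda_\psi(x)\big).$$
Both coordinates can be written with denominator $\ol B^{2p}$ and a numerator of degree at most $2pn$. If $B(z)$ is a unit, the Taylor expansion of $\phi(\psi(z))=\psi(z^p+p\,\delta z)$ gives
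\begin{equation}\label{equiv}
J(\psi(z))=\psi_*(J(z)).
\end{equation}
As $J$ is surjective, it follows that $(\psi_1\circ\psi_2)_*=\psi_{1*}\circ\psi_{2*}$. Differentiating the definition of $\Lambda_\psi$ gives
\begin{equation}\label{lambda}
\Lambda_\psi'=x^{p-1}(\ol\psi')^p-\ol\psi^{\,p-1}\ol\psi'.
\end{equation}

\subsection{The criterion.}

\begin{theor}\label{geom}
Let $f\in\QQ_p(x)$ have good reduction and degree $d$, with $2\leq d<p$. Let $M\geq1$, $T\geq3$ and $I\geq4dM\log T$. Let $Z_0\subset\mathbb A^2_\kappa$ be an irreducible curve on which $x$ is not constant, and let $Z_i$ be the closure of its image under $f^i_*$.

If $\deg Z_i\leq T$ for $0\leq i\leq I$, then $b(\ol f^M)\leq2$.
\end{theor}

Let $E=\kappa(x_0,w_0)$ be the function field of $Z_0$. For $0\leq i\leq I$ put
$$(x_i,w_i)=f^i_*(x_0,w_0),\qquad E_i=\kappa(x_i,w_i),\qquad t_i=[E_i:\kappa(x_i)]\leq T.$$
Let $R_i(x,w)\in\kappa(x)[w]$ be the monic irreducible polynomial, of degree $t_i$, with $R_i(x_i,w_i)=0$.

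\begin{lem}\label{jumps}
One has $t_{i+1}\neq t_i$ for at most $d\log T$ indices $i$. Moreover $[E:E_i]\geq d^i/T$.
\end{lem}

\begin{proof}
Since $p>d$ we have $\ol f'\neq0$, so $E_i=\kappa(x_i,w_{i+1})$. Therefore $t_i\leq t_{i+1}$. Computing $[E_i:\kappa(x_{i+1})]$ in two ways gives
$$dt_i=[E_i:E_{i+1}]\,t_{i+1}.$$
If $t_{i+1}>t_i$ then $[E_i:E_{i+1}]\leq d-1$, and $\log(t_{i+1}/t_i)\geq\log\frac d{d-1}\geq1/d$. This proves the first assertion. The second follows from $[E:E_i]=d^it_0/t_i$.
\end{proof}

\begin{lem}\label{poles}
If $i>3\log T$, the coefficient of $w^{t_i-l}$ in $R_i$ is a polynomial in $x$ of degree at most $2pl$, for every $l$.
\end{lem}

\begin{proof}
For a place $\q$ of $E$ and $x,w\in E$ with $x\neq0$, put
$$\pi_\q(x,w)=\max\{0,\ -\ord_\q w+2p\min(0,\ord_\q x)\}.$$
The inversion $j(x)=1/x$ satisfies $j_*(x,w)=(1/x,-x^{-2p}w)$, and $j_*$ preserves $\pi_\q$.

We claim that $\pi_\q(x_{i+1},w_{i+1})\leq\pi_\q(x_i,w_i)$. Composing $f$ with $j$ on one or both sides, we may suppose that $x_i$ and $x_{i+1}$ are regular at $\q$. The denominator of $\ol f$, evaluated at $x_i$, is then a unit at $\q$. So $w_{i+1}=aw_i+a'$ with $a$ and $a'$ regular at $\q$, and the claim follows.

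Put $\Pi_i=\sum_\q\pi_\q(x_i,w_i)$. Then $\Pi_i\leq\Pi_0\leq T$, because $w_0$ has at most $T$ poles counted with multiplicity. On the other hand $\Pi_i$ is $[E:E_i]$ times the corresponding sum over the places of $E_i$, which is an integer. For $i>3\log T$, lemma~\ref{jumps} gives $[E:E_i]>T$, so $\Pi_i=0$.

Thus $w_i$ is integral over $\kappa[x_i]$, and $x_i^{-2p}w_i$ is regular at all poles of $x_i$. This gives the assertion on the coefficients.
\end{proof}

\begin{proof}[Proof of theorem~\ref{geom}]
Starting from the index $\lfloor3\log T\rfloor+1$, consider $\lfloor d\log T\rfloor+1$ consecutive blocks of $M$ steps. They end at an index at most $I$. By lemma~\ref{jumps} there is thus an $i>3\log T$ with $t_i=t_{i+M}$. Call this number $t$.

Put $\psi=\ol f^M$, $\Lambda=\Lambda_{f^M}$, $R=R_i$ and $R^+=R_{i+M}$. Then
\begin{equation}\label{pull}
R^+\big(\psi(x),\ \psi'(x)^pw+\Lambda(x)\big)=\psi'(x)^{pt}R(x,w).
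\end{equation}
Indeed the two sides vanish at $(x_i,w_i)$, have degree $t$ in $w$, and have the same leading coefficient. In particular $R$ and $R^+$ have the same number $s$ of distinct roots, all with the same multiplicity $p^\nu$.

We construct an integer $\ell\geq1$ and non-zero polynomials $h,h^+\in\kappa[x]$ of degree at most $2\ell$ such that
\begin{equation}\label{field}
h^+\circ\psi=(\psi')^\ell h.
\end{equation}

\smallskip\noindent\emph{Case $s\geq2$.} Let $u_1,\dots,u_s$ be the roots of $R$. Put
$$h=\prod_{a\neq a'}(u_a-u_{a'})^{p^\nu},\qquad \ell=p^{\nu+1}s(s-1),$$
and define $h^+$ in the same way from $R^+$. Up to sign, $h$ is the discriminant of $R$ as a polynomial in $w^{p^\nu}$. By lemma~\ref{poles} it is a polynomial of degree at most $2\ell$, and so is $h^+$. Equation (\ref{field}) follows from (\ref{pull}).

\smallskip
If $s=1$, write $R=w^{p^\nu}-c$ and $R^+=w^{p^\nu}-c^+$, and put $\ell=p^{\nu+1}-1$. The polynomials $c$ and $c^+$ have degree at most $2p^{\nu+1}$. This number is divisible by $p$, so their derivatives have degree at most $2\ell$. Equation (\ref{pull}) reads
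\begin{equation}\label{onesheet}
c^+\circ\psi=(\psi')^{p^{\nu+1}}c+\Lambda^{p^\nu}.
\end{equation}

\smallskip\noindent\emph{Case $s=1$, $\nu\geq1$.} Put $h=c'$ and $h^+=(c^+)'$. They are non-zero because $R$ and $R^+$ are irreducible. Differentiating (\ref{onesheet}) gives (\ref{field}).

\smallskip\noindent\emph{Case $s=1$, $\nu=0$.} Put $h=x^{p-1}+c'$ and $h^+=x^{p-1}+(c^+)'$. They are non-zero because a derivative has no term in $x^{p-1}$. Differentiating (\ref{onesheet}) and using (\ref{lambda}) gives (\ref{field}).

\smallskip
By the bound on the degrees, $\xi=h\,\partial_x^{\otimes\ell}$ and $\xi^+=h^+\partial_x^{\otimes\ell}$ are non-zero regular sections of the $\ell$-th power of the tangent bundle of $\PP^1_\kappa$. Equation (\ref{field}) says that $(d\psi)^{\otimes\ell}\xi=\xi^+\circ\psi$.

Let $x\in\PP^1(\kappa)$ have local degree $e$. The left side vanishes at $x$ to order at least $\ell(e-1)$, and the right side to order $e\ord_{\psi(x)}\xi^+$. Hence
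$$\ord_y\xi^+\geq\ell\Big(1-\frac1{\varepsilon_\psi(y)}\Big)$$
for all $y$. As $\xi^+$ has $2\ell$ zeros, $b(\psi)\leq2$.
\end{proof}

\section{Existence of suitable curves.}\label{curves}

\subsection{Situation.}\label{situation}

Let $F/k$ have degree $m$. Let $v$ be a prime of $F$ of norm $q=p^a$, above a good prime $\p$ with $k_\p=\QQ_p$. Fix an embedding $\ol k\subset\ol\QQ_p$ inducing $v$. Choose $\gamma\in\Gal(\ol\QQ_p/F_v)\subset\Gamma_F$ acting on the residue field as the $q$-th power. It restricts to $\phi^a$ on $\QQ_p^{\nr}$.

\subsection{A curve through the jets of an abelian orbit.}

\begin{theor}\label{curve}
There is a constant $C_1\geq2$, depending only on $k$ and $f$, such that the following holds with $T=(mq)^{C_1}$. Let $\beta\in\PP^1(F^{\ab})$ satisfy $\hh(\beta)\leq1/T$, and suppose that the set $\Sigma$ of its $F$-conjugates lies in $\PP^1(\QQ_p^{\nr})$.

Then some non-zero polynomial in $\kappa[x,w]$ of degree at most $T$ vanishes on $J(\Sigma\cap W)$.
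\end{theor}

\begin{proof}
Let $s=(mq)^{C_0}$, where $C_0$ is a large integer to be fixed below. Put $t=2qs$ and $r=(t+1)^2$. We take $C_1=C_0+5$, so that $T\geq t(q+1)\geq2t$.

We first show that a non-zero form of bidegree $(t,t)$ on $\PP^1\times\PP^1$ vanishes at all the points $(z,\gamma z)$, $z\in\Sigma$. Suppose not. Let $b_0,\dots,b_t$ be the basis of lemma~\ref{basis} in degree $t$. There are then $z_1,\dots,z_r\in\Sigma$ such that
$$\Delta=\det\big(b_i(\wt z_l)\,b_j(\gamma\wt z_l)\big)_{(i,j),\,l}\neq0,$$
where the lifts are taken over $E=F(\beta)$. For a place $u$ of $E$ put
$$\lambda_u=\log|\Delta|_u-t\sum_l\big(G_u(\wt z_l)+G_u(\gamma\wt z_l)\big).$$
This is unchanged when any of the $2r$ vectors is rescaled. By the product formula,
$$\sum_un_u\lambda_u=-2tr\hh(\beta)\geq-r.$$
Above $S$ we have $\lambda_u\leq Cr\log(2t)$, and above the good primes we have $\lambda_u\leq0$.

Now let $u$ lie above $v$. Then $|\cdot|_u=|\sigma(\cdot)|_p$ for some $\sigma\in\Gal(E/F)$. Since this group is abelian,
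$$\sigma(z_l,\gamma z_l)=(y_l,\phi^ay_l),\qquad y_l=\sigma z_l\in\Sigma.$$
Take a primitive lift $\wt y_l\in W^2$. The form $\Theta=X_0^qY_1-X_1^qY_0$, of bidegree $(q,1)$, takes a value divisible by $p$ at $(\wt y_l,\phi^a\wt y_l)$.

Let $V_j$ be the $\ZZ_p$-module of integral forms of bidegree $(t,t)$ divisible by $\Theta^j$. By Gauss's lemma it is saturated in $V_0$. For $1\leq j\leq s$ its rank is
$$(t-jq+1)(t-j+1)\geq r/4.$$
In a basis of $V_0$ adapted to the flag $(V_j)$, the determinant of the values at our $r$ points therefore has valuation at least $sr/4$. The forms $b_i\otimes b_j$ belong to $V_0$, so $\lambda_u\leq-\frac14sr\log p$.

The places above $v$ have total weight at least $1/(m[k:\QQ])$. Adding the estimates and dividing by $r$, we get
$$\frac{s\log2}{4m[k:\QQ]}\leq C\log(4qs)+1.$$
If $C_0$ is large enough in terms of $k$ and $f$, this fails for all $m\geq1$ and $q\geq2$. We fix such a $C_0$, and the required form exists.

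The points $(z,\gamma z)$ are defined over $\QQ_p^{\nr}$, so the form can be chosen over this field. Dehomogenizing gives a non-zero polynomial $R(x,y)$, of degree at most $t$ in each variable, with $R(z,\phi^az)=0$ for $z\in\Sigma\cap W$. Write
$$R(x,x^q+pw)=p^\nu R_1(x,w),$$
with $R_1\in W[x,w]$ non-zero modulo $p$. By induction on $a$,
$$\phi^a(z)\equiv z^q+p(\delta z)^{q/p}\pmod{p^2}\qquad(z\in W).$$
So the non-zero polynomial $\ol R_1(x,w^{q/p})$ vanishes on $J(\Sigma\cap W)$. Its degree is at most $t(q+1)\leq T$.
\end{proof}

\section{Conditions on the prime $p$.}\label{conditions}

We now prove theorem~\ref{main}. Take $M$ and $p_0$ from lemma~\ref{test}, and let $\alpha$, $F$ and $v$ be as in the theorem. We are in the situation of section~\ref{situation}, and all $k$-conjugates of $\alpha$ lie in $\PP^1(\QQ_p^{\nr})$. Let $\Sigma$ be the set of $F$-conjugates of $\alpha$, so that $|\Sigma|\geq N/m$. Let $X\subset\PP^1(\kappa)$ be its reduction.

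\subsection{The number of residues.}

\begin{lem}\label{residues}
One has $|X|\geq N/(Cm^2H)$.
\end{lem}

\begin{proof}
Two distinct points $y,z\in\Sigma$ with the same reduction satisfy $\langle y,z\rangle_\p\geq1$, since they are unramified. By proposition~\ref{pairs}, at most $CNH$ pairs in $\Sigma\times\Sigma$, the diagonal included, have equal reductions. By the Cauchy--Schwarz inequality there are at least $|\Sigma|^2/|X|$ such pairs.
\end{proof}

\subsection{Proof of theorem~\ref{main}.}

Put $T=(mq)^{C_1}$ and $I=\lceil4dM\log T\rceil$. Then $d^I\leq(mq)^C$. If $\hh(\alpha)>1/(d^IT)$, then $N\leq d^ITH$ and we are done.

Otherwise theorem~\ref{curve} applies to $f^i(\alpha)$ for $0\leq i\leq I$. It gives non-zero polynomials $P_i\in\kappa[x,w]$ of degree at most $T$ vanishing on $J(f^i(\Sigma)\cap W)$.

Remove from $X$ the points $x$ such that $\ol f^i(x)=\infty$ for some $0\leq i\leq I$. There are at most $2d^I$ of them. Above each remaining point choose one $z\in\Sigma$. The jets $J(z)$ have distinct first coordinates and lie on the curve $P_0=0$. Some irreducible component $Z_0$ of this curve contains at least $(|X|-2d^I)/T$ of them.

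Suppose that this number exceeds $2pd^IT^2$. Then $x$ is not constant on $Z_0$. Clearing denominators in $P_i\circ f^i_*$ as in section~\ref{jets} gives a polynomial of degree at most $2pd^iT$. By (\ref{equiv}) it vanishes at all our jets, so by B\'ezout's theorem it vanishes on $Z_0$. Thus the closure $Z_i$ of $f^i_*(Z_0)$ is a component of $P_i=0$, and $\deg Z_i\leq T$ for $0\leq i\leq I$. Theorem~\ref{geom} gives $b(\ol f^M)\leq2$, contrary to lemma~\ref{test}.

Therefore
$$|X|\leq2d^I+2pd^IT^3\leq(mq)^C.$$
With lemma~\ref{residues} this gives $N\leq(mq)^CH$.\qed

\section{The choice of a prime $p$.}\label{choice}

Throughout this section $f$ is not special.

\subsection{Ramified primes.}

Let $\alpha$ have degree $N$ over $k$, and let $F/k$ be an extension of degree $m$ such that $F(\alpha)/F$ is abelian.

\begin{lem}\label{support}
An element $\tau\in\Gamma_k$ that moves some $k$-conjugate of $\alpha$ moves at least $N/(2m^2)$ of them.
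\end{lem}

\begin{proof}
Let $s$ be the number of conjugates moved by $\tau$. Let $\Sigma$ be the set of $F$-conjugates of $\alpha$, of size $n\geq N/m$. We may assume $2s<n$. An element of $\Gamma_F$ that fixes one point of $\Sigma$ fixes them all.

If two conjugates $\tau_1,\tau_2$ of $\tau$ lie in the same left coset of $\Gamma_F$, then $\tau_1^{-1}\tau_2\in\Gamma_F$ moves at most $2s$ points, and so fixes $\Sigma$ pointwise. The conjugates of $\tau$ therefore have at most $m$ distinct restrictions to $\Sigma$. Each moves at most $s$ points, and by transitivity every point of $\Sigma$ is moved by one of them. Hence $ms\geq n$.
\end{proof}

Let $\mathcal B$ be the set of rational primes that are at most $p_0$ or that ramify in $k(\alpha)$. Lemma~\ref{support} and corollary~\ref{inertia} give
\begin{equation}\label{bad}
\sum_{p\in\mathcal B}\log p\leq Cm^2H.
\end{equation}

\begin{prop}\label{prime}
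There is a prime $v$ of $F$ satisfying the conditions of theorem~\ref{main} with $p\leq Cm^2H$. Under the GRH there is one with $q\leq(Cm^4H)^3$, provided that $F$ lies in the Galois closure of $k(\alpha)/k$.
\end{prop}

\begin{proof}
By Chebotarev's theorem for the fixed field $k$, the sum of $\log p$ over the primes $p\leq x$ that split completely in $k$ is at least $x/C$ for $x\geq C$. By (\ref{bad}) one of these primes lies outside $\mathcal B$ and is at most $Cm^2H$. Any $v$ above it will do.

For the second assertion put $n=[F:\QQ]$. The field $F$ is unramified outside $\mathcal B$. At a prime of ramification index $e$ above $p$, the exponent of its different is at most $e-1+e\ord_p(e)$. Its discriminant $D_F$ thus satisfies
$$\log|D_F|\leq n\sum_{p\in\mathcal B}(\log p+\log n)\leq Cm^4H.$$
Under the GRH the number of primes of $F$ of norm at most $x$ is
$$\operatorname{Li}(x)+O\big(\sqrt x\,(\log|D_F|+n\log x)\big),$$
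with an absolute implied constant (Lagarias--Odlyzko; see \cite[Th\'eor\`eme 4]{Se}). At most $n\sqrt x$ of them have residue degree greater than one, and at most $n|\mathcal B|\leq Cm^3H$ lie above $\mathcal B$. For $x=(Cm^4H)^3$ with $C$ large, some prime $v$ remains. It has $F_v=\QQ_p$ and satisfies the required conditions.
\end{proof}

\subsection{Proof of theorem~\ref{thmF}.}

Replacing $F$ by its intersection with the Galois closure of $k(\alpha)/k$ does not change the group through which $\Gamma_F$ acts on the conjugates of $\alpha$, and does not increase $m$. We make this replacement. As $\alpha$ is preperiodic, $H=\log(2N)$.

The first prime of proposition~\ref{prime} has $q\leq p^m$. Theorem~\ref{main} gives
$$\log N\leq Cm\big(\log(2m)+\log\log(3N)\big),$$
whence $\log N\leq Cm\log(2m)$. Under the GRH the second prime gives $N\leq(2m\log(3N))^C$, whence $N\leq(2m)^C$.\qed

\subsection{Proof of theorem~\ref{thmK}.}\label{proofK}

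Let $e$ be the exponent of $\Gal(K/k)$, and let $\alpha\in\PP^1(K^{\ab})$ have degree $N$ over $k$. We first choose the field $F$.

\begin{lem}\label{descent}
There is a finite subextension $F$ of $K/k$ such that $F(\alpha)/F$ is abelian and every $\sigma\in\Gamma_k\setminus\Gamma_F$ moves at least $N/2$ conjugates of $\alpha$.
\end{lem}

\begin{proof}
Put $\Sigma=\Gamma_K\cdot\alpha$, and let $U$ be the subgroup of $\Gamma_k$ fixing $\Sigma$ pointwise. It is open and normalized by $\Gamma_K$. Define $F$ by $\Gamma_F=\Gamma_KU$. This group acts on $\Sigma$ through the same abelian group as $\Gamma_K$, so $F(\alpha)/F$ is abelian. It is normal in $\Gamma_k$ because $K/k$ is abelian.

Let $\sigma\notin\Gamma_F$, and suppose that $\sigma$ fixes some $x\in\Sigma$. Identify $\Sigma$ with the abelian group $\Gal(K(x)/K)$ by means of the origin $x$. The formula $\sigma(\tau x)=(\sigma\tau\sigma^{-1})x$, for $\tau\in\Gamma_K$, shows that $\sigma$ acts on $\Sigma$ as a group automorphism. This automorphism is non-trivial since $\sigma\notin U$. So in all cases $\sigma$ fixes at most half of $\Sigma$.

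The same holds for every conjugate of $\sigma$. As the translates of $\Sigma$ partition the set of $k$-conjugates of $\alpha$, the lemma follows.
\end{proof}

Let $F$ be this field and $m=[F:k]$. Let $r$ be the number of good primes of $k$ that ramify in $F$. Each of them has $s_\p\geq N/2$. By corollary~\ref{inertia} the sum of $\log\Nm\p$ over these primes is at most $CH$. Since at most $[k:\QQ]$ of them lie above a given rational prime,
\begin{equation}\label{rbound}
r\log(r+1)\leq CH.
\end{equation}

Put $k'=k(\mu_e)$. By Kummer theory, $Fk'/k'$ corresponds to a group of classes in $k'^*/(k'^*)^e$ whose valuations are divisible by $e$ outside a set of at most $C(r+1)$ primes. The unit theorem and the finiteness of the class group of $k'$ then give
\begin{equation}\label{mbound}
m\leq C^{r+1}.
\end{equation}

The first prime of proposition~\ref{prime} has $q\leq p^e$, because $\Gal(F/k)$ has exponent dividing $e$. Theorem~\ref{main} and (\ref{mbound}) therefore give
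\begin{equation}\label{final}
\log N\leq C\big(r+\log(3H)\big).
\end{equation}

Let $N$ be large, and suppose that $H\leq(\log N)^2$. Then (\ref{final}) gives $r\geq(\log N)/C$, and (\ref{rbound}) gives
$$H\geq\frac1C\log N\,\log\log N.$$
This also holds when $H>(\log N)^2$. Since $H=N\hh(\alpha)+\log(2N)$, there is $N_0=N_0(k,f,e)$ such that
$$\hh(\alpha)\geq\frac{\log N\,\log\log N}{CN}$$
for all $\alpha\in\PP^1(K^{\ab})$ of degree $N\geq N_0$.

In particular the preperiodic points in $\PP^1(K^{\ab})$ have degree less than $N_0$. By Northcott's theorem, only finitely many points have degree less than $N_0$ and height $\hh\leq1$. This proves (1), and extends the lower bound in (2) to the remaining degrees.\qed

\end{document}
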